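\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}

\begin{document}
\title[Gromov's compactness question in every dimension]{Gromov's compactness question for scalar curvature in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which Gromov's compactness question on uniformly positive scalar curvature has a positive answer for orientable manifolds. In general it does so exactly when $n\le3$. For each $n\ge4$ there is a contractible counterexample, which has no complete metric even with nonnegative scalar curvature outside a compact set. For $1$-tame manifolds the answer is positive exactly when $n\ne4$, with no spin or index theoretic hypothesis. Our $1$-tame counterexample in dimension four is spin, and it disproves a conjecture of Weinberger, Xie and Yu.
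\end{abstract}
\maketitle

\section{Introduction}

In \cite[Section 3.6.1]{Gr}, Gromov asked whether complete metrics of uniformly positive scalar curvature obey a compactness principle. Let $X$ be a connected smooth manifold, and write $N_\rho(V)$ for the closed $\rho$-neighborhood of $V\subset X$. Consider the following condition.

\smallskip
\noindent\textbf{(G)} \emph{For every compact $V\subset X$ and every $\rho>0$, there is a Riemannian metric on $X$ with $\Sc\ge1$ for which $N_\rho(V)$ is compact.}

\begin{question}[Gromov]
Does \textup{(G)} imply that $X$ has a complete metric with $\Sc\ge1$?
\end{question}

Weinberger, Xie and Yu \cite{WXY}, building on \cite{CWY}, found spin counterexamples of dimension at least six. These are detected by a $\varprojlim^1$ higher index, which excludes complete metrics of uniformly positive scalar curvature. They conjectured that for spin manifolds the answer is positive when this index vanishes \cite[Conjecture 2]{WXY}, while cautioning that this was unlikely to hold in full generality. They proved it for $1$-tame spin manifolds of dimension $n\ge6$ whose fundamental groups satisfy the unstable relative Gromov--Lawson--Rosenberg conjecture.

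As in \cite{WXY}, we call $X$ \emph{$1$-tame} if it has an exhaustion by compact domains $K_j$ with the following property. The complements $X-K_j$ have the same finite number of components, with finitely presented fundamental groups, and the inclusions $X-K_{j+1}\subset X-K_j$ induce isomorphisms on $\pi_0$ and, componentwise, on $\pi_1$.

Our first main theorem strengthens the negative answer.

\begin{theorem}\label{thm:neg}\leavevmode
\begin{enumerate}
\item For every $n\ge4$ there is a contractible open $n$-manifold which satisfies \textup{(G)}, but has no complete metric whose scalar curvature is nonnegative outside a compact set.
\item There is a $1$-tame spin $4$-manifold which satisfies \textup{(G)}, but has no complete metric of uniformly positive scalar curvature.
\end{enumerate}
\end{theorem}

The $\varprojlim^1$ term of a tower of isomorphisms is zero, so the $\varprojlim^1$ higher index of a $1$-tame spin manifold vanishes. Part (2) therefore disproves \cite[Conjecture 2]{WXY}.

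We outline the constructions. The manifold in (1) is an increasing union of copies of $S^{n-2}\times D^2$, in the manner of the Whitehead manifold. Each copy is knotted in the next, so that a finite cover of the end contains infinitely many disjoint domains which dominate the torus. We then prove that such domains are incompatible with $\Sc\ge0$ at infinity (Proposition \ref{prop:tori}). Chow \cite{Chow} has obtained related obstructions from domains escaping to infinity, under the assumption of \emph{uniformly} positive scalar curvature. Without uniformity, distance from the region of negative curvature is of no help. We instead use the Borsuk--Ulam theorem to find an area minimizing boundary that avoids this region, and we let the potential of a Callias operator jump across it. No regularity theory is needed. Calibrations of minimizing boundaries were used by Wang and Zhu \cite{WZ1} in a similar way, to estimate the conformal Laplacian.

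The end of the manifold in (2) is assembled from copies of a flat orbifold with positive definite intersection form. Definiteness prevents the contributions of these copies from cancelling, however the end is cut into pieces.

Our second main theorem shows that the dimensions in Theorem \ref{thm:neg} are optimal.

\begin{theorem}\label{thm:pos}
Suppose that $X$ satisfies \textup{(G)}. Then $X$ has a complete metric with $\Sc\ge1$ in each of the following cases:
\begin{enumerate}
\item $X$ is $1$-tame and $\dim X\ge5$;
\item $X$ is orientable and $\dim X\le3$.
\end{enumerate}
\end{theorem}

Part (1) removes the spin and Gromov--Lawson--Rosenberg hypotheses from the positive result of \cite{WXY}, and it includes dimension five. Part (2) follows quickly from the classification of Gromov \cite{Gr} and Wang \cite{Wang}. Both parts rest on the following compactness statement, which holds for all manifolds.

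\begin{theorem}\label{thm:comp}
Let $V$ be a compact subset of a Riemannian manifold of dimension $n\ge3$. Suppose that $N_{25}(V)$ is compact and that $\Sc\ge1$ on it. Then some open set $U$ with $V\subset U\subset N_{25}(V)$ has a complete metric with $\Sc\ge1$.
\end{theorem}

For $n\le7$, statements of this kind are accessible through $\mu$-bubbles \cite{WZ1}. Chen \cite{Chen} has combined that approach with surgery to study interiors of compact manifolds of dimension $5$, $6$ and $7$. To reach all dimensions we use a graph of prescribed mean curvature, as in the work of Schoen and Yau on Jang's equation \cite{SY81}. Wang and Zhu \cite{WZ2} used such a graph, followed by a conformal change, to improve a metric that is already complete. We start from a compact region and let the graph blow up over the boundary of $U$; compare \cite{JW}.

We do not treat nonorientable $3$-manifolds. In dimensions $n\ge5$ we do not decide \cite[Conjecture 2]{WXY} beyond the $1$-tame case.

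Section \ref{sec:pre} collects the standard tools and proves Theorem \ref{thm:comp}. Theorem \ref{thm:neg} is proved in Section \ref{sec:neg}, and Theorem \ref{thm:pos} in Section \ref{sec:pos}.

\section{Preliminaries}\label{sec:pre}

A \emph{domain} is a smooth submanifold of codimension zero. A compact manifold is \emph{collared psc} if it has a metric of positive scalar curvature which is a product near the boundary. This property is preserved by interior surgeries of codimension at least three \cite{GL80,SY79}, and by attaching the trace of such a surgery on the boundary \cite{Ga}. By Perelman's work, a closed orientable $3$-manifold of positive scalar curvature is a connected sum of spherical space forms and copies of $S^2\times S^1$.

\begin{lemma}\label{lem:G}
Suppose that $X$ is exhausted by collared psc domains $K_j$ such that no component of $X-K_j$ is relatively compact. Then $X$ satisfies \textup{(G)}.
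\end{lemma}

\begin{proof}
Let $V\subset\Int K_j$. Rescale so that $\Sc>1$ on $K_j$, and stretch a collar until $N_\rho(V)\subset\Int K_j$. The relation $\Sc>1$ is open and invariant under diffeomorphisms. Over each $1$-jet of a metric it defines a half-space, so formal solutions extend. Gromov's relative $h$-principle \cite[Section 7.2]{EM} now extends the metric from $K_j$ to $X$.
\end{proof}

\begin{lemma}\label{lem:surg}
Let $M$ have a complete metric with $\Sc>1$. Perform finitely many surgeries of codimension $\ge3$ inside each member of a locally finite family of disjoint compact domains. The resulting manifold has a complete metric with $\Sc>1$.
\end{lemma}

\begin{proof}
A metric is complete if and only if there is a proper function $\varphi\ge0$ with $|d\varphi|<1$. We carry such a function through one surgery, along a sphere $S$.

The construction of \cite{GL80} loses arbitrarily little scalar curvature (see \cite[Theorem 3.1]{BD}), so it preserves $\Sc>1$. It replaces a thin tube around $S$ by two parts. The first is a hypersurface in $M\times\R$ ending in a product $\partial N_\delta(S)\times[0,L]$, where $L$ may be chosen freely. The second is a cap. Pull $\varphi$ back to the first part, interpolate along the product between $\varphi$ and one of its values on the tube, and use that constant on the cap. For large $L$ we still have $|d\varphi|<1$. The new values lie between the extreme values of $\varphi$ on the given compact domain. Hence $\varphi$ is still proper after all the surgeries.
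\end{proof}

We use normal $B$-structures for a fibration $B\to BO$, as in \cite{Kr}. The next lemma is standard.

\begin{lemma}\label{lem:bord}
Let $M_1$ be a compact $B$-manifold of dimension $n\ge5$ such that $M_1\to B$ is $2$-connected.
\begin{enumerate}
\item Interior surgeries make the structure map of any compact $B$-manifold of dimension $\ge5$ a $2$-connected map.
\item If $M_0$ is $B$-bordant to $M_1$ relative to the boundary, then $M_1$ is obtained from $M_0$ by interior surgeries of codimension $\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy $B$ has a finite $2$-skeleton, so (1) is achieved by surgeries of dimension $0$ and $1$. Apply (1) to a bordism $W$. Then $\pi_2(W,M_1)$ is a finitely generated module. Since $\pi_2M_1\to\pi_2B$ is onto, it is generated by spheres in $W$ that are null-homotopic in $B$. Surgery on these makes $(W,M_1)$ $2$-connected. As $\dim W\ge6$, the bordism is then built on $M_1$ from handles of index $\ge3$ \cite{Wall}. Turning it upside down gives (2).
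\end{proof}

The following result is used only for Theorem \ref{thm:neg}(2). It is stated in this form in \cite[Theorem 1.1]{Chen}.

\begin{theorem}[{\cite[Section 3]{WZ1}}]\label{thm:WZ}
A connected orientable noncompact manifold of dimension $4\le n\le7$ with a complete metric of uniformly positive scalar curvature is exhausted by collared psc domains.
\end{theorem}

Next we recall Callias operators; see \cite{CZ} for their use in scalar curvature. Let $M$ be a complete spin $n$-manifold, and let $\D$ be the Dirac operator on the graded spinor bundle of $TM\oplus\R^n$. For $e\in\R^n$, let $\sigma(e)$ be $\sqrt{-1}$ times Clifford multiplication by $e$. For a bounded measurable map $\Psi\colon M\to\R^n$, the operator $\D_\Psi=\D+\sigma(\Psi)$ is odd and self-adjoint. If $\Psi$ has locally bounded variation, integration by parts gives
\begin{equation}\label{eq:callias}
\|\D_\Psi\xi\|^2\ge\|\D\xi\|^2+\int|\Psi|^2|\xi|^2-\sum_{a=1}^n\int|\xi|^2\,|D\Psi_a|
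\end{equation}
for smooth compactly supported $\xi$. Here $|D\Psi_a|$ is the total variation measure, and $\|\D\xi\|^2=\int|\nabla\xi|^2+\frac14\Sc|\xi|^2$.

If $\|\D_\Psi\xi\|\ge c\|\xi\|$, with $c>0$, for all $\xi$ supported outside some compact set, then $\D_\Psi$ is Fredholm \cite{An}. Suppose that $\Psi$ is Lipschitz and bounded away from zero outside a compact set. Then for large $\lambda$ the index of $\D_{\lambda\Psi}$ is $\pm\deg\Psi$, where $\deg\Psi$ counts zeros with signs. Indeed, after a compactly supported perturbation the index localizes to nondegenerate zeros, and each contributes its sign.

\subsection{Complete metrics on open subsets}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Embed a neighborhood of $N_{25}(V)$ isometrically in a closed $n$-manifold $(N,g)$. Choose a smooth $\psi\colon N\to[0,6]$ with $\psi=0$ on $V$, $\psi=6$ outside $N_{25}(V)$, and $|\nabla\psi|\le\frac14$. For $M\ge1$, define an odd function $\Phi\colon\R\to\R$ by
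\[
\Phi'=\frac{1+\Phi^2}{\sqrt{1+\Phi^2/M^2}},\qquad\Phi(0)=0 .
\]
Then $\frac12(1+|\Phi|)\le\Phi'\le1+\Phi^2$, and $\Phi(\pi/2)\to\infty$ as $M\to\infty$. Fix a smooth $\tau_0\colon\R\to[0,1]$ which is positive exactly on $(-\infty,3)$. For $0<\varepsilon\le1$, put $\tau=\tau_0+\varepsilon$, and define $\beta$ by $\beta'=\tau(\beta)$ and $\beta(0)=0$. We solve
\begin{equation}\label{eq:graph}
\dv\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}=\Phi(s-\psi),\qquad s=\beta(f).
\end{equation}

\emph{Step 1: estimates and existence.} The maximum principle gives $0\le s\le6$. The graph of $f$ in $N\times\R$ has metric $\hat g=g+df^2$, upward normal $\nu$, second fundamental form $A$ and mean curvature $\Phi=\Phi(s-\psi)$. Put $v=\langle\nu,\partial_t\rangle=(1+|\nabla f|^2)^{-1/2}$, and let $\Delta$ be the Laplacian of $\hat g$. Then $\Delta f=\Phi v$, and the Jacobi equation for $v$ reads
\begin{equation}\label{eq:jacobi}
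-\frac{\Delta v}{v}=|A|^2+\operatorname{Ric}(\nu,\nu)+\Phi'\cdot\Big(\tau\frac{1-v^2}{v}-v\langle\nabla f,\nabla\psi\rangle\Big),
\end{equation}
where $\tau=\tau(s)=\beta'(f)$.

Below, constants are independent of $\varepsilon$ and $M$. The quotients $\beta''/\beta'=\tau'$ and $\beta'''/\beta'=(\tau\tau')'$ are bounded for $s\in[0,6]$, and $|df|_{\hat g}\le1$. Hence $\Delta\tau/\tau\ge-C(1+|\Phi|)$. At a maximum point of $\tau/v$ we have $\Delta\tau/\tau-\Delta v/v\le0$. Since $\tau\le2$ and $v|\nabla f|\le1$, equation \eqref{eq:jacobi} gives there
\[
\Phi'\cdot(\tau/v-3)\le C'(1+|\Phi|)\le2C'\Phi'.
\]
Consequently, everywhere on $N$,
\begin{equation}\label{eq:grad}
|\nabla s|\le\tau/v\le C_1 .
\end{equation}

For fixed $\varepsilon$ and $M$ this bounds $f$ in $C^1$, and elliptic regularity bounds all higher derivatives. The right side of \eqref{eq:graph} has positive derivative in $f$, so the linearization is invertible. The continuity method, applied to $\lambda\psi$ with $0\le\lambda\le1$ and starting from $f=0$, produces a smooth solution.

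\emph{Step 2: location of the graph.} We claim that $|s-\psi|\le2$ if $M$ is large. Otherwise, by \eqref{eq:grad}, either $s-\psi>\pi/2$ or $s-\psi<-\pi/2$ on a ball $B$ of a fixed radius. The vector field in \eqref{eq:graph} has norm at most one. Integrating over $B$ gives $\Phi(\pi/2)\operatorname{vol}B\le\operatorname{area}\partial B$, which fails for large $M$. Fix such an $M$.

Let $\varepsilon\to0$. By \eqref{eq:grad}, a subsequence of the functions $s$ converges uniformly. Keep the name $s$ for the limit and put $U=\{s<3\}$. The claim gives $V\subset U\subset N_{25}(V)$. On compact subsets of $U$, the functions $\tau$ are bounded below, so the functions $f$ are bounded in $C^1$. They therefore subconverge smoothly on $U$ to a solution with $\varepsilon=0$, which still satisfies \eqref{eq:jacobi} and \eqref{eq:grad}.

\emph{Step 3: the metric.} On $U$, put $g'=v^{2/(n-1)}\hat g$. The Gauss equation says $\Sc_{\hat g}=\Sc_g-2\operatorname{Ric}(\nu,\nu)+\Phi^2-|A|^2$. With the conformal change formula and \eqref{eq:jacobi}, we obtain
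\[
v^{2/(n-1)}\Sc_{g'}=\Sc_{\hat g}-2\frac{\Delta v}{v}+\frac{n}{n-1}|d\log v|^2_{\hat g}\ \ge\ 1+\Phi^2-\tfrac12\Phi'\ \ge\ \tfrac12 .
\]
As $v\le1$, we have $\Sc_{g'}\ge\frac12$.

Along a curve leaving every compact subset of $U$, the function $s$ tends to $3$. By \eqref{eq:grad}, the $g'$-length of the curve is at least
\[
\int v^{1/(n-1)}|df|\ \ge\ c\int\tau_0(s)^{-(n-2)/(n-1)}|ds|.
\]
This is infinite, because $\tau_0(s)\le C(3-s)^2$ and $n\ge3$. So $g'$ is complete, and we rescale it.
\end{proof}

\section{Negative answers in dimensions four and higher}\label{sec:neg}

\subsection{An obstruction to nonnegative scalar curvature at infinity}

Let $N$ be a connected Riemannian $n$-manifold, and let $w\colon N\to[\frac12,1]$ be smooth. Let $\mathcal Z$ be the set of measurable vector fields $Z$ with $|Z|\le w$ and $\dv Z=0$. It is convex, symmetric and weak$^*$ compact. Let $\Omega$ be a set of locally finite perimeter in an open subset of $N$, or of a cover of $N$. Write $\chi$ for its characteristic function and $\partial\Omega$ for the support of $|D\chi|$. We say that $Z$ \emph{calibrates} $\Omega$ if
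\begin{equation}\label{eq:cal}
\int\eta w\,|D\chi|=-\int\chi\,Z(\eta)
\end{equation}
for all compactly supported Lipschitz functions $\eta$. For an arbitrary $\Omega$ and $\eta\ge0$, the left side is at least the right side.

Calibrated sets satisfy the usual density estimates
\begin{equation}\label{eq:dens}
cr^{n-1}\le|D\chi|(B_r(p))\le c^{-1}r^{n-1}\qquad(p\in\partial\Omega,\ r\le r_0),
\end{equation}
with $c$ and $r_0$ uniform for $p$ lying over a compact subset of $N$. Indeed, \eqref{eq:cal} gives $|D\chi|(B_r)\le2\frac{d}{dr}\operatorname{vol}(\Omega\cap B_r)$, and the same holds for the complement of $\Omega$. The isoperimetric inequality then bounds both volumes below by a multiple of $r^n$, and the relative isoperimetric inequality gives the lower bound in \eqref{eq:dens}.

\begin{lemma}\label{lem:cal}
For each compact $K'\subset N$ there is an integer $k$ with the following property. Given closed compactly supported $1$-forms $\alpha_1,\dots,\alpha_k$, there are a unit vector $x\in\R^k$, a field $Z\in\mathcal Z$ and a locally bounded function $u$ such that the following holds. Let $\pi\colon M\to N$ be a cover on which $\alpha=\sum x_j\alpha_j$ has a primitive $\theta_0$. Then for almost every $s$ the set $\Omega=\{\theta_0+u\circ\pi>s\}$ is calibrated by $Z$, and $\partial\Omega\cap\pi^{-1}(K')=\emptyset$.
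\end{lemma}

\begin{proof}
We first find compactly supported $1$-forms $\gamma_1,\dots,\gamma_m$ with this property: if $\int\gamma_a(Z)=0$ for all $a$, and $Z$ calibrates $\Omega$ in $B_{r_0}(p)$ with $p\in K'$, then $p\notin\partial\Omega$. Suppose that no initial segment of an $L^1$-dense sequence of forms works. Then there are fields $Z_i\to0$ weak$^*$, calibrating sets $\Omega_i$ with boundary points $p_i\to p\in K'$. We may assume that $\chi_i$ converges in $L^1$ near $p$. For a fixed cutoff $\eta$ equal to $1$ near $p$, the right side of \eqref{eq:cal} tends to zero. This contradicts \eqref{eq:dens}.

Put $k=m+1$. The linear map $Z\mapsto(y,z)=\big((\int\alpha_j(Z))_j,(\int\gamma_a(Z))_a\big)$ sends $\mathcal Z$ onto a compact convex symmetric subset of $\R^k\times\R^m$. For $\varepsilon>0$ and $x\in S^{k-1}$, the function $\langle x,y\rangle-\varepsilon|(y,z)|^2$ has a unique maximum point on this set. That point is continuous and odd in $x$. By the Borsuk--Ulam theorem, it has $z=0$ for some $x$. Letting $\varepsilon\to0$, we obtain a unit vector $x$ and a field $Z$ which maximizes $\int\alpha(Z)$ over $\mathcal Z$ and annihilates all the $\gamma_a$.

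By the Hahn--Banach theorem, this maximum equals $\inf\int w|\alpha+du|$, taken over $u\in C_c^\infty(N)$. For a minimizing sequence $u_i$, the nonnegative functions $w|\alpha+du_i|-(\alpha+du_i)(Z)$ therefore tend to zero in $L^1$. After subtracting constants, the $u_i$ subconverge in $L^1_{\rm loc}$ to some $u\in BV_{\rm loc}$. Put $\theta=\theta_0+u\circ\pi$. Lower semicontinuity gives
\[
\int\eta w\,|D\theta|\le-\int\theta\,Z(\eta)\qquad(\eta\ge0).
\]
By the coarea and layer cake formulas, the two sides are the integrals over $s$ of the two sides of \eqref{eq:cal} for $\Omega=\{\theta>s\}$. The reverse inequality holds for each $s$, so almost every such set is calibrated. Its boundary misses $\pi^{-1}(K')$ by the choice of the $\gamma_a$.

Finally, if $s$ lies between the essential bounds of $\theta$ on a small ball, then $\partial\{\theta>s\}$ meets that ball. By \eqref{eq:dens} and the coarea formula, such levels have finite measure. So $u$ is locally bounded.
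\end{proof}

\begin{proposition}\label{prop:tori}
Let $N$ be a connected spin manifold of dimension $n\ge3$. Suppose that it contains pairwise disjoint compact connected domains $A_1,A_2,\dots$, with maps $f_j\colon(A_j,\partial A_j)\to(\R^n/\Z^n,0)$ of nonzero degree. Then $N$ has no complete metric with $\Sc\ge0$ outside a compact set.
\end{proposition}

\begin{proof}
Suppose that it has one, with $\Sc\ge0$ outside a nonempty compact domain $K$. Summing small multiples of Dirichlet Green potentials on $N-\Int K$, and extending over $K$, we get a smooth function $\ge\frac12$ which is strictly superharmonic outside $K$. A conformal change by this function preserves completeness. So we may assume $\Sc>0$ outside $K$.

Choose $w$ equal to $\frac12$ on $K$ and to $1$ outside a compact set $K'$. Choose $\Lambda>0$ so large that
\[
q:=\tfrac14\Sc+(1-w^2)\Lambda^2>0\quad\text{on }N.
\]
We may take each $f_j$ smooth and zero near $\partial A_j$, and we extend it by zero to $N$. Apply Lemma \ref{lem:cal} to the forms $\alpha_j=f_j^*dy_n$, where $y_1,\dots,y_n$ are the coordinates of the torus. Changing all signs if necessary, fix $j$ with $x_j>0$.

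\emph{Step 1: a cover.} Let $C$ be a component of the pullback to $A_j$ of $\R^n\to\R^n/\Z^n$. Then $f_j$ lifts to a proper map $F\colon C\to\R^n$ with $F(\partial C)\subset\Z^n$, of nonzero degree over $\R^n-\Z^n$. Let $M\to N$ be the cover corresponding to the image of $\pi_1C$. Since $f_j$ extends to $N$, the manifold $C$ embeds in $M$, and $\pi_1C\to\pi_1M$ is onto.

Each component of $M-\Int C$ contains exactly one component of $\partial C$. Otherwise some loop would cross a component of $\partial C$ exactly once, and could not be homotoped into $\Int C$. We extend $F$ to $M$ by making it locally constant outside $C$.

On $C$ we have $\alpha=x_j\,dF_n$. Hence $\alpha$ is exact on $M$, with a primitive $\theta_0$ equal to $x_jF_n$ on $C$. Let $\Omega\subset M$ be one of the calibrated sets from Lemma \ref{lem:cal}. Then $w=1$ on $\partial\Omega$. Let $d$ be the signed distance to $\partial\Omega$, positive on the side of $\Omega$. On the $R$-ball around a point $p\in C$, the function $\theta_0+u\circ\pi$ differs from $x_jF_n(p)$ by at most a constant depending on $R$. Therefore $d\to\pm\infty$ as $F_n\to\pm\infty$ on $C$.

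\emph{Step 2: a small potential.} For $\delta,\kappa\in(0,1]$, let $\Psi\colon M\to\R^n$ be the composite of
\[
\delta\,\big(F_1-\tfrac12,\ \dots,\ F_{n-1}-\tfrac12,\ \kappa d\big)
\]
with the radial retraction onto the closed unit ball. Outside $\Int C$ we have $|\Psi|\ge\delta/2$. On $C$ we have $|\Psi|=1$ outside a compact set. The linear homotopy from $\kappa d$ to $F_n$ on $C$ keeps all zeros in a compact subset of $\Int C$. Thus $\deg\Psi=\deg F\ne0$.

Write $\|d\Psi\|=\sum_a|d\Psi_a|$. Choose $\delta$ so that $\|d\Psi\|\le\frac12\min\{1,\min_{A_j}q\}$ on $C$ for every $\kappa\le1$. Then choose $\kappa$ so that $\|d\Psi\|\le\delta^2/8$ outside $C$. For some $c>0$ we now have
\begin{enumerate}
\item[(a)] $q+|\Psi|^2-\|d\Psi\|\ge c$ on $M$;
\item[(b)] $|\Psi|\ge\delta/2$ and $|\Psi|^2\ge2\|d\Psi\|$ outside a compact set.
\end{enumerate}

\emph{Step 3: a jump.} Put $\psi=\Lambda(2\chi-1)$, where $\chi$ is the characteristic function of $\Omega$. Since $w=1$ on $\partial\Omega$ and $\dv Z=0$, equation \eqref{eq:cal} with $\eta=|\xi|^2$ gives
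\[
\int|\xi|^2\,|D\psi|=-\int\psi\,Z(|\xi|^2)\le2\Lambda\int w|\xi||\nabla\xi|\le\int|\nabla\xi|^2+w^2\Lambda^2|\xi|^2 .
\]
For $\lambda\ge1$ and $0\le t\le1$, consider $B_{\lambda,t}=\D+\sigma(\lambda\Psi+t\psi e_n)$. Because $\psi\Psi_n\ge0$, we have $|\lambda\Psi+\psi e_n|^2\ge\lambda^2|\Psi|^2+\Lambda^2$. So \eqref{eq:callias} yields
\[
\|B_{\lambda,1}\xi\|^2\ge\int\big(q+\lambda^2|\Psi|^2-\lambda\|d\Psi\|\big)|\xi|^2 .
\]
By (a), $B_{1,1}$ is invertible. By (b), $B_{\lambda,1}$ is Fredholm for all $\lambda\ge1$.

By (b) and \eqref{eq:callias}, we also have $\|B_{\lambda,0}\xi\|^2\ge\frac18\lambda^2\delta^2\|\xi\|^2$ for $\xi$ supported outside a compact set. For large $\lambda$ this dominates the perturbation $t\psi$, so $B_{\lambda,t}$ is Fredholm for all $t$. These operators depend continuously on $(\lambda,t)$ through bounded perturbations. Hence
\[
0=\operatorname{ind}B_{1,1}=\operatorname{ind}B_{\lambda,0}=\pm\deg\Psi\ne0,
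\]
a contradiction.
\end{proof}

\subsection{Contractible examples}

Let $n\ge4$. The exterior of a knotted $S^{n-2}\subset S^n$ has boundary $S^{n-2}\times S^1$. A circle in $S^n$ is unknotted, so its exterior is $Q:=S^{n-2}\times D^2$. Consider a compact manifold whose boundary components are copies of $S^{n-2}\times S^1$. A \emph{$6$-cover} of it is a finite cover in which each boundary component has degree six over its image. Since $S^{n-2}\times S^1$ has only one connected $6$-fold cover, gluing diffeomorphisms lift to $6$-covers.

Let $J\subset S^n$ be the iterated spin of the trefoil. Its group is $\langle a,b\mid aba=bab\rangle$, with meridians $a$ and $b$. Let $\gamma\subset S^n-J$ be a circle representing $ba^{-1}$. It has linking number zero with $J$. Let $W$ be the exterior of $J\cup\gamma$, with boundary $\partial_JW\sqcup\partial_\gamma W$.

\begin{lemma}\label{lem:W}
There is a connected $6$-cover $W'\to W$ of degree $216$, and a class $\phi\in H^1(W';\Z)$ which vanishes over $\partial_JW$ but not on every component over $\partial_\gamma W$.
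\end{lemma}

\begin{proof}
Removing a circle does not change $\pi_1$. Let $\zeta=e^{\pi i/3}$. Sending $a$ to $z\mapsto\zeta z$ and $b$ to $z\mapsto\zeta z+1$ defines a surjection $\pi_1W\to\Z[\zeta]\rtimes\Z/6$. It sends $\gamma$ to translation by $1$. In the quotient $(\Z[\zeta]/6)\rtimes\Z/6$, of order $216$, both $a$ and $\gamma$ have order six. Let $W'$ be the corresponding regular cover. The resulting map $\pi_1W'\to6\Z[\zeta]\cong\Z^2$ kills the conjugates of $a^6$, but not $\gamma^6$. Take for $\phi$ a suitable coordinate of it.
\end{proof}

Call a knot in $S^n$ \emph{toral} if its exterior has a connected $6$-cover $Y$ with a map $(Y,\partial Y)\to(T^n,0)$ of nonzero degree.

\begin{lemma}\label{lem:toral}
There is a toral knot in $S^n$ for every $n\ge4$.
\end{lemma}

\begin{proof}
Let $(*)_n$ be the statement that, for some knot in $S^n$, the $6$-fold cyclic branched cover has a finite cover which maps to $T^n$ with nonzero degree. The $3$-fold cyclic branched cover of the figure eight knot is flat \cite{Zi}. The $6$-fold cover maps to it with degree two, so $(*)_3$ holds.

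A toral knot in $S^n$ gives $(*)_n$. To see this, pull $Y$ back to the $6$-fold cyclic cover of the exterior. The result is a trivial cover over the boundary, so it extends over the branched cover. The map to $T^n$ extends by a constant and has nonzero degree on some component.

It remains to construct a toral knot in $S^n$ from $(*)_{n-1}$. Let $F$ be the branched cover given by $(*)_{n-1}$. Let $\hat F\to F$ be a connected cover of degree $d$, with a map $h\colon\hat F\to T^{n-1}$ of nonzero degree. Let $E$ be the exterior of the $6$-twist spin of the given knot. By Zeeman's theorem \cite{Ze}, $E$ fibers over the circle, with fiber $F$ minus a ball and with monodromy of order six. Hence $E$ has the $6$-cover
\[
E'=(\hat F-d\text{ balls})\times S^1 .
\]
We may assume $h=0$ on the $d$ balls. Let $t\in H^1(E';\Z)$ be the class of the circle factor. It restricts to a generator on each boundary component.

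Identify the exterior of $\gamma$ with a tubular neighborhood of the twist spun knot. Then $J$ becomes a satellite knot in $S^n$, with exterior $W\cup_{\partial_\gamma W}E$. Number the $36$ components of $\partial W'$ over $\partial_\gamma W$. Take $d$ copies of $W'$ and $36$ copies of $E'$. Glue the $i$th copy of $E'$ to the $i$th of these components in every copy of $W'$. This gives a connected $6$-cover $Y$ of the exterior of the satellite.

On the $i$th component, $\phi$ agrees with $\phi_it$ for some integer $\phi_i$. By the Mayer--Vietoris sequence, there is a class in $H^1(Y;\Z)$ equal to $\phi$ on each copy of $W'$ and to $\phi_it$ on the $i$th copy of $E'$. It vanishes on $\partial Y$, so it is represented by a map $(Y,\partial Y)\to(S^1,0)$. Choose $i$ with $\phi_i\ne0$. Map $Y$ to $T^{n-1}$ by $h$ on the $i$th copy of $E'$ and by $0$ elsewhere. Together these give a map $(Y,\partial Y)\to(T^n,0)$ of degree $\pm\phi_i\deg h\ne0$.
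\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}(1)]
Let $K\subset S^n$ be a toral knot with meridian $\mu$, and let $A$ be the exterior of $K\cup\mu$. Tubular neighborhoods $\nu K$ and $\nu J$ are copies of $Q$. So are $\nu K\cup A$ and $\nu J\cup W$, being exteriors of circles. Starting from $Q_1=Q$, and identifying $Q_j$ with $\nu K$ or $\nu J$, define
\[
Q_{j+1}=Q_j\cup A\quad(j\text{ odd}),\qquad Q_{j+1}=Q_j\cup W\quad(j\text{ even}),\qquad X=\bigcup_jQ_j .
\]
For even $j$, the inclusion $Q_j\subset Q_{j+1}$ is up to homotopy a self-map of $S^{n-2}$ of degree $\operatorname{lk}(J,\gamma)=0$. Thus all homotopy groups of $X$ vanish, and $X$ is contractible. Each $Q_j\cong S^{n-2}\times D^2$ is collared psc, so $X$ satisfies (G) by Lemma \ref{lem:G}.

Place $\mu$ in a boundary collar of the exterior of $K$. The definition of a toral knot then gives a connected $6$-cover $A'\to A$, of degree $6d$ say, and a map $(A',\partial A')\to(T^n,0)$ of nonzero degree. Take $36$ copies of $A'$ over each copy of $A$, and $d$ copies of $W'$ over each copy of $W$. All these covers have degree $216d$, so they glue to a finite cover of $X-\Int Q_1$. Some component of it contains infinitely many copies of $A'$. Let $N$ be the double of this component, which is spin.

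A complete metric on $X$ with $\Sc\ge0$ outside a compact set would induce such a metric on $N$, after smoothing along the compact doubling locus. This contradicts Proposition \ref{prop:tori}.
\end{proof}

\subsection{A tame example in dimension four}

We first describe some standard pieces. For $m\ge1$, let $O_m$ be the disk bundle over $S^2$ with Euler number $-m$, and let $L_m=\partial O_m$. Boundary components will always be glued by isomorphisms of circle bundles.

Let $T(m,p)$ be the circle bundle over the three-holed $3$-sphere which is a cobordism from $L_m\sqcup L_p$ to $L_{m+p}$. It has $\chi=0$, $b_1=0$ and $b_3=2$, so $b_2=1$. The associated disk bundle has boundary $T(m,p)\cup O_m\cup O_p\cup(-O_{m+p})$. By additivity of the signature, $T(m,p)$ is positive definite. We also have
\begin{equation}\label{eq:split}
O_m\cup T(m,p)\cong O_{m+p}\,\#\,(-O_p),
\end{equation}
compatibly with the circle bundles on the boundary. Indeed, form the connected sum equivariantly at points of the zero sections. Both sides are then circle bundles over the three-holed sphere, with the same Euler numbers, whose fibers are collapsed over one boundary sphere.

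Let $R_m$ be the circle bundle over a $3$-ball with $m$ holes, with a copy of $L_1=S^3$ over each hole filled in by a $4$-ball. It is made of $m$ balls and $m-1$ pieces $T(\cdot,1)$. Thus $R_m$ is simply connected and positive definite of rank $m-1$, and $\partial R_m=L_m$. Moreover $R_m\cup T(m,p)\cup R_p=R_{m+p}$.

Both $O_m$ and $R_m$ are collared psc. For $O_m$, use torpedo metrics on the fibers. For $R_m$, give the base a metric of positive scalar curvature with round cylindrical collars, use homogeneous connections on the collars, and shrink the fibers. The resulting Berger spheres are isotopic to round ones through positive scalar curvature, so they can be capped.

Each of our circle bundles has a \emph{projectable} spin structure, pulled back from the base, and it extends over $R_m$. When the Euler class is even there is one other spin structure, which extends over the disk bundle.

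Let $\Gamma\subset\HH$ be the ring of Hurwitz quaternions, and put $b=(1+\qi)/2$. Let $\epsilon\colon Q_8\to\Z/2$ have kernel $\langle\qi\rangle$. Since $2b\in\Gamma$ and $qb\equiv b \pmod\Gamma$ for $q\in Q_8$, the maps
\[
y\mapsto qy+c,\qquad q\in Q_8,\quad c\in\epsilon(q)b+\Gamma,
\]
form a crystallographic group $G$ with translation lattice $\Gamma$. Actions of this kind appear in Fujiki's classification \cite{Fu}. Let $P$ be $\HH/G$ with cone neighborhoods of the singular points removed, so that $\pi_1P=G$.

\begin{lemma}\label{lem:P}
For a suitable orientation and spin structure on $P$, the following hold.
\begin{enumerate}
\item $\partial P=L_{p_1}\sqcup\dots\sqcup L_{p_7}$ with $(p_a)=(4,4,2,4,4,4,4)$. The spin structure is projectable exactly on the first three components.
\item For suitable paths from a base point to the boundary components, the fibers $g_1,\dots,g_7$ generate $G$. The elements $g_4,\dots,g_7$ normally generate $G$.
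\item $H^2(P;\R)=H^2(G;\R)$ is positive definite of rank three.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y$ is fixed by an element with linear part $\qi$, then $(1-\qi)y\in\Gamma$. Since $(1-\qj)(1-\qi)^{-1}\in\Gamma$, also $(1-\qj)y\in\Gamma$. So $y$ is not fixed by any element with linear part $\qj$, and all stabilizers are cyclic.

On the torus $\HH/\Gamma$, the element $-1\in Q_8$ has $16$ fixed points, and each of $\qi,\qj,\qk$ has $4$. Hence there are two singular points of order four for each of $\qi,\qj,\qk$, and one of order two. List those of type $\qi$ first, and the one of order two next.

Left multiplication acts trivially on one of the two summands $\Lambda^2_\pm\HH$, and $Q_8$ has no invariants in the other. Orient $\HH$ so that the invariant forms are self-dual. This gives (3). For $q=\qi,\qj,\qk$, left multiplication by $q$ is a complex structure inducing the opposite orientation. So the link of a singular point of order $p$, with the circle action of $e^{tq}$, is $-L_p$. The corresponding component of $\partial P$ is $L_p$.

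Define the spin structure by lifting $y\mapsto qy+c$ to $(-1)^{\epsilon(q)}(q,1)\in SU(2)\times SU(2)$. It is projectable on a link exactly when the free circle action lifts to it. This happens exactly when $\epsilon$ vanishes on the stabilizer. So (1) holds.

Every element of $G$ with linear part $\ne1$ has a fixed point. Those with linear part $\qj$ or $\qk$ generate $G$, which gives the second assertion of (2). The elements $y\mapsto\qi y$ and $y\mapsto\qi y+\lambda$, with $\lambda=(1-\qi+\qj-\qk)/2$, fix the inequivalent points $0$ and $(1+\qj)/2$. So we may take them, up to inversion, as $g_1$ and $g_2$. Then $\langle g_1,\dots,g_7\rangle$ maps onto $Q_8$ and contains the translations in $\Z[\qi,\qj]\lambda$. These have index two in $\Gamma$, because $\lambda$ is a unit. The subgroup thus has index at most two, so it is normal, and so it equals $G$.
\end{proof}

Attach copies of $-O_4$ to the last four boundary components of $P$, and call the result $P^+$. By Lemma \ref{lem:P}, it is simply connected, spin, and positive definite of rank $7$. So is $R=R_4\#R_4\#R_2$, which has the same spin boundary. The two have equal Euler characteristics, and $P^+\cup(-R)$ is spin with signature zero, hence a spin boundary. By Kreck's stable classification \cite[Theorem 2]{Kr}, for some $r$ there is a diffeomorphism
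\begin{equation}\label{eq:stable}
P^+\,\#\,r(S^2\times S^2)\cong R\,\#\,r(S^2\times S^2)\quad\text{relative to the boundary.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:neg}(2)]
\emph{Construction.} Put $C_a=R_{p_a}$ for $a\le3$, and $C_a=O_4$ for $a\ge4$. Form
\[
B_a=C_a\cup T(p_a,p_a)\cup T(2p_a,p_a)\cup T(3p_a,p_a)\cup\cdots .
\]
The $l$th piece $T(lp_a,p_a)$ has one unused boundary component $L_{p_a}$. Attach to it the $a$th boundary component of a copy $P_l$ of $P$, using the same identification for all $l$. The resulting manifold $X^0$ is spin by Lemma \ref{lem:P}(1).

Let $\tau_{al}$ be a path from the base point of $P_l$ to that of $P_{l+1}$. It follows the paths of Lemma \ref{lem:P}(2) to the $a$th boundary components, and in between it runs through the $l$th and $(l+1)$st pieces of $B_a$. Perturb the loops $c_{al}=\tau_{al}\tau_{1l}^{-1}$, for $2\le a\le7$ and $l\ge1$, to disjoint embedded circles. Let $X$ be obtained from $X^0$ by spin surgery on all these circles, and by connected sum with $r(S^2\times S^2)$ inside $C_1$.

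Let $K_j^0\subset X^0$ be the union of the $C_a$, the first $j$ pieces $T$ of each $B_a$, and $P_1,\dots,P_j$. Each of the six circles $c_{aj}$ leaves $K_j^0$ along one arc. Add tubular neighborhoods of these arcs to $K_j^0$ as $1$-handles. Then perform the connected sums, and the surgeries on the $c_{al}$ with $l\le j$. This gives an exhaustion of $X$ by domains $K_j$ with connected complements.

\emph{Tameness.} The space $X^0-K_j^0$ is a graph of spaces. Its vertex groups are a copy $G_l$ of $G$ for each $l>j$, and the seven groups $\Z/p_a$ generated by the fibers of the $B_a$. The loops $c_{al}$ with $l>j$ give a basis of the fundamental group of the graph. Killing them leaves the free product of the $G_l$, with the copies of each $g_a$ identified. As the $g_a$ generate $G$, this group is $G$. Removing arcs does not change $\pi_1$. So $\pi_1(X-K_j)=G$, compatibly for all $j$, and $X$ is $1$-tame.

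\emph{Condition \textup{(G)}.} For $a\ge4$, by \eqref{eq:split}, the part of $B_a$ in $K_j^0$ is $O_{4(j+1)}\#j(-O_4)$. So $K_j^0$ is obtained by $0$-surgeries from four copies of $O_{4(j+1)}$ and one connected manifold. The latter consists of the parts of $B_1,B_2,B_3$ in $K_j^0$, with $j$ copies of $P^+$ attached.

After adding $r(S^2\times S^2)$, we can use \eqref{eq:stable} to replace the copies of $P^+$ by $R$, one at a time, reusing the same $r$ summands. Hence $K_j^0\#r(S^2\times S^2)$ is obtained by $0$-surgeries from a disjoint union of manifolds $O_m$, $R_m$ and $S^2\times S^2$. It is therefore collared psc, and so is $K_j$. Lemma \ref{lem:G} gives (G).

\emph{The obstruction.} Let $E\subset X$ be the complement of the pieces $C_a$, where $C_1$ includes the added summands. As above, $\pi_1E=G$. The corresponding part $E^0$ of $X^0$ consists of positive definite pieces glued along rational homology spheres. The circles $c_{al}$ are independent in $H_1(E^0;\R)$, so every class in $H_2(E;\R)$ comes from their complement in $E^0$. Hence the intersection form of $E$ is positive semidefinite.

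Fix a nonzero invariant constant $2$-form $\omega_0$ on $\HH$. It defines a class $\omega\in H^2(E;\R)$ which is nonzero on each $P_l$.

Suppose that $X$ has a complete metric with $\Sc\ge1$. For large $l$, choose a closed connected surface $S\subset P_l$, disjoint from the circles, with $\omega(S)\ne0$ and $N_{25}(S)\subset\Int E$. By Theorems \ref{thm:comp} and \ref{thm:WZ}, there is a connected collared psc domain $Y$ with $S\subset Y\subset\Int E$.

The components of $\partial Y$ have virtually free fundamental groups, so $\omega|_{\partial Y}=0$. Lift $\omega$ to $H^2(Y,\partial Y;\R)$, and let $z\in H_2(Y;\R)$ be the dual class. Then $z\cdot S=\omega(S)\ne0$, so semidefiniteness forces $z\cdot z>0$. This number does not depend on the lift, because $\omega|_{\partial Y}=0$.

Let $\tilde Y\to Y$ be the $8$-fold cover defined by $G\to Q_8$, and let $f\colon\tilde Y\to T^4=\HH/\Gamma$ be the classifying map. On each boundary component, the induced homomorphism to $\Gamma$ factors through a free group. So we may assume that $f$ maps $\partial\tilde Y$ into the $1$-skeleton of $T^4$. The degree of $f$ relative to this skeleton is then defined, and
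\[
\deg f\cdot\int_{T^4}\omega_0^2=8\,z\cdot z\ne0 .
\]

Attach infinite cylinders to $\tilde Y$. This gives a complete spin manifold with $\Sc\ge c>0$. Given $\varepsilon>0$, pull back a large finite cover of $T^4$, and compose the lift of $f$ with a strongly contracting map of degree one to $S^4$. The image of the boundary is one-dimensional, and we contract it to a point slowly along the cylinders. The resulting map to $S^4$ is constant at infinity and $\varepsilon$-contracting on $2$-vectors. It has nonzero degree on some component, since the cylinders have two-dimensional image. For $\varepsilon$ small compared with $c$, no such map exists, by Gromov and Lawson \cite[Section 6]{GL83}. This contradiction completes the proof.
\end{proof}

\section{Positive answers for tame manifolds and in dimension three}\label{sec:pos}

For closed $X$ there is nothing to prove, so let $X$ be noncompact. In the $1$-tame case we show that $X$ is obtained from one of the open sets of Theorem \ref{thm:comp} by two rounds of surgery.

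\begin{proof}[Proof of Theorem \ref{thm:pos}(1)]
By Siebenmann's theorem \cite[Theorem 3.10]{Si}, there is an exhaustion by compact connected domains $K_j$ with the following property. Put $Y_j=\partial K_j$, $E_j=X-\Int K_j$ and $A_j=K_{j+1}-\Int K_j$. Then the inclusions $Y_j\subset E_j$ and $E_{j+1}\subset E_j$ induce isomorphisms on $\pi_0$ and, componentwise, on $\pi_1$. By van Kampen's theorem, so does $A_j\subset E_j$. These properties persist for subsequences.

Discard finitely many terms so that, in each end, either every $E_j$ contains a $2$-sphere on which $w_2\ne0$, or none does. In the first case, pass to a subsequence so that every $A_j$ contains such a sphere.

By (G) and Theorem \ref{thm:comp}, there is a relatively compact connected open set $U\supset K_1$ with a complete metric of $\Sc>1$. Omitting some terms, assume $U\subset\Int K_2$. Exhaust $U$ by compact domains $U_j$ with $U_1=K_1$, and put
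\[
\Sigma_j=\partial U_j,\qquad P_j=U_{j+1}-\Int U_j,\qquad C_j=K_j-\Int U_j\quad(j\ge2).
\]
Let $C_1$ be empty. Then $P_j\cup C_{j+1}=C_j\cup A_j$ for all $j\ge1$.

All our surgeries take place outside $K_1$. We treat the components of $E_1$ separately, and so assume that $E_1$ is connected. Let $E_1\to B\to BO$ be its normal $1$-type \cite{Kr}. Thus $\pi_1B=\pi_1E_1$, and $\pi_2B$ is the image of $w_2\colon\pi_2E_1\to\Z/2$. All the pieces above inherit $B$-structures. By our choices, $A_j\to B$ is $2$-connected, and $Y_j\to B$ is an isomorphism on $\pi_1$.

For $j\ge2$, use Lemma \ref{lem:bord}(1) to change $C_j$ by interior surgeries into $C_j'$, with $C_j'\to B$ $2$-connected. Let $C_1'$ be empty. The double $C_j'\cup_{Y_j}(-C_j')$ also maps $2$-connectedly to $B$, by van Kampen's theorem. Relative to its boundary, it is $B$-bordant to $\Sigma_j\times[0,1]$, by means of $C_j'\times[0,1]$. By Lemma \ref{lem:bord}(2), it is obtained from $\Sigma_j\times[0,1]$ by surgeries of codimension $\ge3$. Insert this double into $U$ at $\Sigma_j$, for every $j\ge2$. By Lemma \ref{lem:surg}, the resulting manifold $U'$ has a complete metric with $\Sc>1$.

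The hypersurfaces $Y_j$ cut $U'$ into $K_1$ and the pieces $(-C_j')\cup P_j\cup C_{j+1}'$. Relative to its boundary, such a piece is $B$-bordant to
\[
(-C_j)\cup P_j\cup C_{j+1}=(-C_j)\cup C_j\cup A_j,
\]
and hence to $A_j$. By Lemma \ref{lem:bord}(2), it can be turned into $A_j$ by interior surgeries of codimension $\ge3$. Doing so for all $j$ turns $U'$ into $X$. A second application of Lemma \ref{lem:surg} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}(2)]
In dimension one, no metric has $\Sc\ge1$. In dimension two, (G) and Bonnet's diameter estimate force $X$ to be compact.

Let $\dim X=3$. By Theorem \ref{thm:comp}, each compact subset of $X$ lies in a connected open set with a complete metric of $\Sc\ge1$. By Gromov \cite[Section 3.10.2]{Gr} and Wang \cite[Theorem 1.1]{Wang}, such an open set is a possibly infinite connected sum of spherical space forms and copies of $S^2\times S^1$. Hence $X$ is exhausted by compact connected domains $K_j$, bounded by spheres, which become finite connected sums of this kind when capped off.

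Cap off $K_1$ and the components of each $K_{j+1}-\Int K_j$. Each resulting closed manifold is a connected summand of some capped $K_j$. By uniqueness of the prime decomposition, it is again such a connected sum, so it has a metric with $\Sc>1$. The manifold $X$ is obtained from the disjoint union of these closed manifolds by a locally finite family of $0$-surgeries. Lemma \ref{lem:surg} gives the required metric.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} N. Anghel, \emph{An abstract index theorem on non-compact Riemannian manifolds}, Houston J. Math. 19 (1993).
\bibitem{BD} C. B\"ar and M. Dahl, \emph{Surgery and the spectrum of the Dirac operator}, J. Reine Angew. Math. 552 (2002).
\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).
\bibitem{CWY} S. Chang, S. Weinberger and G. Yu, \emph{Positive scalar curvature and a new index theory for noncompact manifolds}, J. Geom. Phys. 149 (2020).
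\bibitem{Chen} S. Chen, \emph{Uniformly positive scalar curvature on manifold interiors}, arXiv:2610.07608.
\bibitem{Chow} T.-K. A. Chow, \emph{Nonexistence of complete metrics with uniformly positive scalar curvature}, arXiv:2609.10442.
\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, AMS, 2002.
\bibitem{Fu} A. Fujiki, \emph{Finite automorphism groups of complex tori of dimension two}, Publ. RIMS 24 (1988).
\bibitem{Ga} P. Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. 5 (1987).
\bibitem{Gr} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem{GL80} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem{GL83} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
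\bibitem{JW} X. Jiang and Z. Wang, \emph{Hyperbolic comparison and rigidity for the hyperspherical radius}, arXiv:2610.28450.
\bibitem{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).
\bibitem{Si} L. Siebenmann, \emph{The obstruction to finding a boundary for an open manifold of dimension greater than five}, thesis, Princeton, 1965.
\bibitem{Wall} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).
\bibitem{Wang} J. Wang, \emph{Topology of $3$-manifolds with uniformly positive scalar curvature}, arXiv:2212.14383.
\bibitem{WZ1} Z. Wang and J. Zhu, \emph{Quadratic scalar curvature decay and uniform positivity in dimensions four through seven}, arXiv:2609.03676.
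\bibitem{WZ2} Z. Wang and J. Zhu, \emph{Uniform positive scalar curvature from supercritical quadratic decay}, arXiv:2610.05933.
\bibitem{WXY} S. Weinberger, Z. Xie and G. Yu, \emph{On Gromov's compactness question regarding positive scalar curvature}, arXiv preprint, December 2021.
\bibitem{Ze} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).
\bibitem{Zi} B. Zimmermann, \emph{On the Hantzsche--Wendt manifold}, Monatsh. Math. 110 (1990).
\end{thebibliography}
\end{document}
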